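\documentclass[10pt]{amsart}
\usepackage{amssymb}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ntn}[thm]{Notation}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\ep}{\varepsilon}
\newcommand{\dt}{\delta}
\newcommand{\sm}{\sigma}
\newcommand{\Ld}{\Lambda}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Alt}{\mathrm{Alt}}
\newcommand{\Fix}{\mathrm{Fix}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\ov}{\overline}

\title[C*-algebras of topological full groups]{Real rank zero for the
C*-algebras of the simple groups of Cantor minimal systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\setcounter{section}{-1}

\begin{abstract}
Let $T$ be a minimal homeomorphism of the Cantor set, and let $G$ be the commutator subgroup of its topological full group. We prove that $C^*(G)$ has real rank zero. This answers a question which Scarparo asked for odometers, and it covers all of the finitely generated simple amenable groups of Juschenko and Monod. These algebras are never AF. The proof carries Phillips's method of interpolating projections across a rank gap over to algebras which are not simple.
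\end{abstract}

\maketitle

\section{Introduction}

Let $T$ be a minimal homeomorphism of the Cantor set, let $[[T]]$ be its topological full group, and let $G$ be the commutator subgroup of $[[T]]$. The group $G$ is simple, and it is finitely generated exactly when $T$ is a subshift~\cite{Mt,BM}. Juschenko and Monod~\cite{JM} proved that it is amenable, thus obtaining the first infinite finitely generated simple amenable groups. Scarparo~\cite{Sc} studied the image of $C^*(G)$ in the Koopman representation. He showed that this quotient has real rank zero but is not AF, and he asked whether $C^*(G)$ itself has real rank zero when $T$ is an odometer.

We prove that $C^*(G)$ has real rank zero for every $T$ (Theorem~\ref{Main}).

Earlier results on amenable groups point the other way. Real rank zero of the group C*-algebra forces local finiteness for nilpotent groups~\cite{Kn}, for finitely generated elementary amenable groups~\cite{Sc}, and for elementary amenable groups of finite Hirsch length~\cite{Mz}. Conjecture~1.1 of~\cite{Mz} predicts this for all amenable groups, and our theorem shows that it fails for every one of the groups~$G$. For nonamenable groups, reduced algebras of real rank zero appear in~\cite{DR}, and regularity of reduced algebras has recently been proved for some nonamenable topological full groups~\cite{KP,Ar}. Those algebras are simple. Ours have an infinite descending chain of ideals, and this is the main difficulty.

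The method comes from Phillips~\cite{Ph}. To place a projection between two functions of a selfadjoint element, he finds a $K_0$-class of the right size, and then goes far enough out in a direct system that the gap in ranks between the two functions absorbs the remaining obstruction. We use his theorem to treat the subquotients of the chain, which are Morita equivalent to simple direct limits of recursive subhomogeneous algebras. We then prove a relative form of his interpolation result. It combines a projection which works modulo an ideal with one which works up to an error of small rank. The two differ by a $K_0$-class of the quotient, and the rank gap absorbs this difference provided that the class has a lift whose part in the ideal is small. Most of the work goes into producing such lifts.

We do not determine the stable rank of $C^*(G)$, and we do not treat actions of groups other than~$\Z$.

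Section~\ref{Sec:Pre} contains notation and facts about alternating groups. The interpolation result is in Section~\ref{Sec:Int}. We analyze the chain of ideals in Section~\ref{Sec:Ideals} and construct the lifts in Section~\ref{Sec:Thin}. The main theorem is proved in Section~\ref{Sec:Main}.

\section{Preliminaries}\label{Sec:Pre}

We first fix notation and quote known results. We then introduce certain finite subgroups of $G$ and prove two lemmas on their representations.

We write $a \precsim b$ for Cuntz subequivalence in $M_\infty(A)$. We often use the facts that $(a+b)^*(a+b) \precsim a^*a \oplus b^*b$, and that $\|a-b\|<\ep$ implies $(a-\ep)_+ \precsim b$ for positive $a$ and $b$. Traces are extended to matrices without normalization.

\begin{ntn}\label{Basic}
Throughout, $T$ is a minimal homeomorphism of the Cantor set $X$. The group $[[T]]$ consists of the homeomorphisms $g(x)=T^{n_g(x)}x$ with $n_g \colon X\to\Z$ continuous, and $G=[[T]]'$. For a nonempty clopen set $U$, we let $T_U\in[[T]]$ be the first return map to $U$, we let $G_U$ be the group of elements of $G$ supported in $U$, and we let $I(U)$ be the augmentation ideal of $C^*(G_U)$.

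Except in Section~\ref{Sec:Int}, $A=C^*(G)$, with canonical trace $\tau_\infty$. Let $B=C(X)\rtimes_T\Z$, with canonical unitary $u$, and let $B_U=1_UB1_U$. Define $\pi\colon A\to B$ and $\pi_n\colon A\to B^{\otimes n}$ by
\[
\pi(g)=\sum_k u^k 1_{\{n_g=k\}}, \qquad \pi_n(g)=\pi(g)^{\otimes n}.
\]
Here $\pi_0$ is the trivial character. Invariant probability measures $\mu_1,\dots,\mu_n$ give a tracial state on $B^{\otimes n}$, and hence one on $A$, namely $g\mapsto\prod_i\mu_i(\Fix(g))$. For $N\ge1$, let $\cT_N$ be the set of all these tracial states with $n\ge N$.
\end{ntn}

\begin{thm}\label{Known}
Let $U\subset X$ be nonempty and clopen.
\begin{itemize}
\item[(1)] (\cite{JM}.) The group $G$ is amenable. In particular $\tau_\infty$ is faithful.
\item[(2)] (\cite{Mt,BM}.) The group $G_U$ is the commutator subgroup of the topological full group of $(U,T_U)$, and it is simple.
\item[(3)] (\cite{Pt1,Pt2,El}.) The algebra $B_U\cong C(U)\rtimes_{T_U}\Z$ is simple, has stable rank one, and is a unital direct limit of finite direct sums of matrix algebras over $C(S^1)$. The classes of clopen subsets of $U$ generate $K_0(B_U)_+$, and the canonical unitary generates $K_1(B_U)$.
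\item[(4)] (Section~3 of~\cite{Sc}.) The algebra $\pi(I(U))$ is a nonzero hereditary subalgebra of $B_U$.
\end{itemize}
\end{thm}

The first assertion of~(2) follows from Matui's description of $G$ as the common kernel of the index and the signature, since both are unchanged on passing to an induced system.

A \emph{Kakutani--Rokhlin partition} $\cP$ is a finite partition of $X$ into clopen \emph{levels} $T^lY_t$ with $0\le l<L_t$. The levels with a given $t$ form a \emph{tower} of height $L_t$, and $Y=\bigcup_tY_t$ is the \emph{base}. Any nonempty clopen set is the base of such a partition, which can be taken to refine a given clopen partition. A permutation of the levels of a tower defines an element of $[[T]]$, and even permutations lie in $G$.

\begin{dfn}\label{Block}
Suppose we are given disjoint sets of levels of $\cP$, called \emph{blocks}, each contained in one tower and having at least five elements. The product of the alternating groups of the blocks is a \emph{block group}. When the blocks are the towers, we call it $Q(\cP)$.
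\end{dfn}

Fix $y_0\in X$ and a refining sequence $(\cP_j)$ of Kakutani--Rokhlin partitions which generates the topology and whose bases decrease to $\{y_0\}$; see~\cite{HPS}. The least height in $\cP_j$ tends to infinity. The groups $Q_j=Q(\cP_j)$ increase, and we set $Q=\bigcup_jQ_j$. By minimality, for each nonempty clopen set $U$ there is $c>0$ such that, for large $j$, at least a proportion $c$ of the levels of every tower of $\cP_j$ lie in $U$.

The next lemma is a simple form of a factorization in~\cite{GM}.

\begin{lem}\label{Factor}
Let $g\in G$ satisfy $|n_g|\le R$, with $R\ge1$. Suppose that $n_g$ is constant on the levels of $\cP$, and that all heights are at least $2R+5$. Let $Y$ be the base, and set $\partial=\bigcup_{-R\le l<R}T^lY$. Then $g=g_0g_1$ with $g_0\in Q(\cP)$ and $g_1\in G_\partial$.
\end{lem}

\begin{proof}
The set $\partial$ consists of the lowest $R$ and the highest $R$ levels of each tower. The map $g$ sends the other levels of a tower injectively to levels of the same tower. Extend this injection to an even permutation of the tower. This defines $g_0$, and $g_0^{-1}g$ is the identity off $\partial$.
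\end{proof}

\begin{dfn}\label{Depth}
The \emph{depth} $d(\sm)$ of an irreducible representation $\sm$ of $\Alt(L)$ is the least $d$ such that $\sm$ occurs in $(\C^L)^{\otimes d}$. The depth of an irreducible representation of a block group $\Ld$ is the sum of the depths of its tensor factors. We let $P^\Ld_N\in\C[\Ld]$ be the central projection corresponding to the irreducible representations of depth less than $N$.
\end{dfn}

The constituents of $\pi|_\Ld$ are the trivial representation and the standard representations of the blocks. So $\sm$ occurs in $\pi_n|_\Ld$ exactly when $d(\sm)\le n$, that is,
\begin{equation}\label{Eq:Ker}
\ker(\pi_{N-1})\cap\C[\Ld]=(1-P_N^\Ld)\,\C[\Ld].
\end{equation}
In particular, $\Ld\subset\Ld'$ implies $P_N^{\Ld'}\le P_N^\Ld$.

Recall that the Specht module $V_\lambda$ of $S_L$ occurs in $(\C^L)^{\otimes d}$ exactly when $\lambda_1\ge L-d$, and that $V_\lambda$ and $V_{\lambda'}$ have the same restriction to $\Alt(L)$. Thus, if $\sm$ occurs in $V_\lambda$, then $\lambda_1,\lambda_1'\le L-d(\sm)$. If $L>2d(\sm)+1$, then $\sm$ is the restriction of some $V_\lambda$ with $\lambda_1=L-d(\sm)$.

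\begin{lem}\label{Cycles}
Let $k\ge1$ and $L\ge12k$, and let $\sm$ be an irreducible representation of $\Alt(L)$ of depth at least $k$. Then there are disjoint $3$-cycles $c_1,\dots,c_k$ such that $\sm\bigl(\prod_i(1-c_i)\bigr)\ne0$.
\end{lem}

\begin{proof}
Suppose that the largest number of factors in a nonzero product of this kind is $m<k$. The range of such a product is fixed by all $3$-cycles on the remaining $L-3m$ points. By Frobenius reciprocity, $r=d(\sm)\le3m$, so $L\ge4r$ and $\sm$ is the restriction of some $V_\lambda$ with $\lambda_1=L-r$.

Remove from $\lambda$ the last two boxes of the first row and one corner box below the first row. The removed skew shape affords the permutation representation of $S_3$. We can do this $r$ times in succession. So the restriction of $V_\lambda$ to $(S_3)^r$ contains $(\C^3)^{\otimes r}$, whence $m\ge r\ge k$. This is a contradiction.
\end{proof}

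The following lemma is in the spirit of the classification of characters in~\cite{DM}. We write $\tr_\sm$ for the normalized character of $\sm$.

\begin{lem}\label{Char}
Let $F\subset Q$ be finite and let $\ep>0$.
\begin{itemize}
\item[(1)] For large $N$, we have $|\tau(g)-\tau_\infty(g)|<\ep$ for all $\tau\in\cT_N$ and $g\in F$.
\item[(2)] For large $j$, the following holds. If $\sm$ is an irreducible representation of $Q_j$ of depth $d\ge1$, then there is $\tau\in\cT_d$ with $|\tr_\sm(g)-\tau(g)|<\ep$ for all $g\in F$.
\end{itemize}
\end{lem}

\begin{proof}
We may assume $1\notin F$. There is $c>0$ such that, for large $j$, each $g\in F$ moves at least a proportion $c$ of the levels of every tower of $\cP_j$. So $\mu(\Fix(g))\le1-c$ for every invariant probability measure $\mu$. This gives~(1).

Roichman's theorem~\cite{Ro} provides absolute constants $b>0$ and $q\in(0,1)$ such that, for $L\ge5$ and $g\in S_L$ moving $m$ points,
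\[
|\tr_{V_\lambda}(g)|\le\max\bigl(q,\ \lambda_1/L,\ \lambda_1'/L\bigr)^{bm}.
\]
For large $j$, each $g\in F$ has two cycles of equal length in every tower, since its order is fixed. So the constituents of $V_\lambda|_{\Alt(L)}$ have the same normalized character at $g$ as $V_\lambda$ has. Multiplying over the towers gives $|\tr_\sm(g)|\le\theta^d$, where $\theta=\max(q,1/e)^{bc}<1$. Hence there is $d_0$ such that for $d\ge d_0$ any $\tau\in\cT_d$ will do.

Suppose $d<d_0$. Then fewer than $d_0$ tensor factors $\sm_t$ of $\sm$ are nontrivial. Let $d_t=d(\sm_t)$. For large $j$, the character of $\sm_t$ is one of finitely many polynomials in the numbers $a_i$ of $i$-cycles. This polynomial has degree $d_t$ when $a_i$ is given weight $i$, and the coefficient of $a_1^{d_t}$ is positive (Section~I.7 of~\cite{Mc}). Therefore $\tr_{\sm_t}(g)=(a_1(g)/L_t)^{d_t}+O(1/L_t)$. Weak* limits of uniform measures on longer and longer orbit segments are invariant. So for large $j$ there is, for each $t$, an invariant probability measure $\mu_t$ with $\mu_t(\Fix(g))$ as close as we wish to $a_1(g)/L_t$ for all $g\in F$. Take $\tau(g)=\prod_t\mu_t(\Fix(g))^{d_t}$.
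\end{proof}

\section{Interpolation modulo an ideal}\label{Sec:Int}

In this section $A$ is an arbitrary unital C*-algebra. Our goal is Proposition~\ref{Interp}, which plays the part of Proposition~3.5 of~\cite{Ph}. For a projection $e\in M_\infty(A)$, we regard $h\oplus0_e$ as an element of the corner with identity $1\oplus e$. We call a selfadjoint element of a unital C*-algebra \emph{regular} if it is a limit of invertible selfadjoint elements. Thus real rank zero means that all selfadjoint elements are regular.

\begin{dfn}
Let $h$ be selfadjoint and let $\dt>0$. A projection $p$ \emph{splits $h$ within $\dt$} if $pf(h)=f(h)$ for all continuous $f$ vanishing on $[-\dt,\infty)$, and $pf(h)=0$ for all continuous $f$ vanishing on $(-\infty,\dt]$.
\end{dfn}

The first lemma is standard; compare Section~2 of~\cite{BP}.

\begin{lem}\label{Split}
If some projection splits $h$ within $\dt$, then $h$ is within $2\dt$ of an invertible selfadjoint element. If $h$ is regular, then for every $\dt>0$ some projection splits $h$ within $\dt$.
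\end{lem}

\begin{proof}
If $p$ splits $h$ within $\dt$, then $(h-\dt)_+-(-h-\dt)_++\dt(1-2p)$ is invertible and is within $2\dt$ of $h$.

Now let $h$ be regular. Choose a continuous $\varphi\colon\R\to[0,1]$ which is $1$ near $0$ and vanishes outside $(-\dt,\dt)$. Set $\psi=(1-\varphi)\chi_{(-\infty,0)}$. If $h'$ is invertible and selfadjoint, with negative spectral projection $p'$, then $p'=\psi(h')+\varphi(h')^{1/2}p'\varphi(h')^{1/2}$. So for $h'$ close enough to $h$, the element $y=\psi(h)+\varphi(h)^{1/2}p'\varphi(h)^{1/2}$ is within $\frac14$ of $p'$. It satisfies the two equations required of a splitting projection, and hence so does $\chi_{(1/2,\infty)}(y)$.
\end{proof}

Matrix congruences like the one in the next proof go back to~\cite{BE}. One is used to absorb a small defect in Theorem~6.1 of~\cite{ELNW}.

\begin{lem}\label{Schur}
Let $h$ and $h_0$ be selfadjoint elements of a corner of $M_\infty(A)$, with $h_0$ regular in that corner. Let $e$ be a projection with $|h-h_0|\precsim e$. Then $h\oplus0_{e\oplus e}$ is regular.
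\end{lem}

\begin{proof}
After small perturbations, we may assume that $h_0$ is invertible and that $h=h_0+z_1^*z_1-z_2^*z_2$, with $z_i=ez_i$. For $t>0$, we have
\[
\begin{pmatrix}h&tz_1^*&-tz_2^*\\ tz_1&t^2e&0\\ -tz_2&0&-t^2e\end{pmatrix}
=m^*\begin{pmatrix}h_0&0&0\\0&t^2e&0\\0&0&-t^2e\end{pmatrix}m,
\qquad
m=\begin{pmatrix}1&0&0\\ z_1/t&e&0\\ z_2/t&0&e\end{pmatrix}.
\]
The right hand side is invertible. Let $t\to0$.
\end{proof}

\begin{lem}\label{Homot}
Let $h$ be a selfadjoint element of a corner of $M_r(A)$. Let $q$ and $q'$ be projections in this corner which split $h$ within $\dt$ and have the same class in $K_0(A)$. Then, for large $s$, the projections $q\oplus1_s\oplus0_s$ and $q'\oplus1_s\oplus0_s$ are joined by a path of projections which split $h\oplus0_{2s}$ within $\dt$.
\end{lem}

\begin{proof}
Set $w=(1_r-q')\oplus1_{s-r}\oplus0_{s-r}$. For large $s$, the projections $1_s\oplus0_s$, $q'\oplus w$, and $q\oplus w$ are homotopic in $M_{2s}(A)$. This gives all but the second of the homotopies
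\[
q\oplus1_s\oplus0_s\simeq q\oplus q'\oplus w\simeq q'\oplus q\oplus w\simeq q'\oplus q'\oplus w\simeq q'\oplus1_s\oplus0_s,
\]
and they leave the first summand fixed. For the second, conjugate $q\oplus q'$ by scalar rotation matrices. If $q$ and $q'$ both fix $f(h)$, or both annihilate it, then the rotated projections do the same to $f(h)\oplus0$.
\end{proof}

\begin{prp}\label{Interp}
Let $J$ be an ideal in $A$, and let $e\in A$ be a projection. Call a projection $x\in M_k(A)$ \emph{small} if $z\precsim e$ for every positive $z\in xM_k(J)x$. Let $h\in A$ be selfadjoint and let $\dt>0$. Assume:
\begin{itemize}
\item[(1)] $A/J$ has real rank zero.
\item[(2)] Every element of $K_0(A/J)$ is the difference of the classes of the images of two small projections.
\item[(3)] For every $s$, the identity of $M_s(A/J)$ lifts to a small projection in $M_s(A)$.
\item[(4)] There is a small projection $E\in A$ such that $h-EhE$ is regular.
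\item[(5)] There is a continuous $g\ge0$, vanishing outside $(2\dt,3\dt)$, with $e^{\oplus24}\precsim g(h)$.
\end{itemize}
Then some projection in $A$ splits $h$ within $3\dt$.
\end{prp}

\begin{proof}
Bars denote images modulo $J$. By~(4) and Lemmas~\ref{Schur} and~\ref{Split}, there is a projection $p_1\le1\oplus E\oplus E$ which splits $h\oplus0_{E\oplus E}$ within $\dt$. By~(1), there is a projection $p_2\in A/J$ which splits $\ov h$ within $\dt$.

We first deform $p_1$ so that it agrees with $p_2$ modulo $J$. By~(2), we have $[p_2]-[\ov{p_1}]=[\ov x]-[\ov{x'}]$ with $x$ and $x'$ small. In the corner with identity $1\oplus E\oplus E\oplus x\oplus x'$ and in its quotient, set
\[
q=p_1\oplus x\oplus0, \qquad q'=p_2\oplus0\oplus0\oplus0\oplus\ov{x'}.
\]
Then $[\ov q]=[q']$. Apply Lemma~\ref{Homot} to $\ov q$ and $q'$, obtaining $s$ and a path. Let $P$ be a small lift of $1_s$, and set
\[
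F=E\oplus E\oplus x\oplus x'\oplus P\oplus P, \qquad F_0=0\oplus0\oplus0\oplus x'\oplus P\oplus0.
\]
Let $C$ be the corner with identity $1\oplus F$, and set $H=h\oplus0_F$. Our path lies in $\ov C$, and joins the image of $q\oplus P\oplus0$ to $p_2\oplus\ov{F_0}$.

If $p$ and $p'$ are nearby projections on the path, then the unitary part of $p'p+(1-p')(1-p)$ conjugates $p$ to $p'$. It acts as the identity, on both sides, on $f(\ov H)$ whenever $f$ vanishes on $[-\dt,\dt]$. Choose a continuous $\varphi\ge0$ which is $1$ on $[-\dt,\dt]$ and vanishes outside $(-2\dt,2\dt)$. The path is then implemented by a path of unitaries in $1+\varphi(\ov H)\ov C\varphi(\ov H)$ starting at $1$. So its final unitary lifts to a unitary $v$ with $v-1$ in the closure of $\varphi(H)C\varphi(H)$. The projection $p_3=v(q\oplus P\oplus0)v^*$ splits $H$ within $2\dt$, and $\ov{p_3}=p_2\oplus\ov{F_0}$.

We next replace $F$ by $e'=e^{\oplus24}$. With respect to $1\oplus F$, write
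\[
p_3=(\alpha\oplus F_0)+k, \qquad k=\begin{pmatrix}0&\beta\\ \beta^*&\gamma\end{pmatrix}.
\]
The entries of $k$ are in $J$. Since $F$ is a direct sum of six small projections, every positive $z=FzF$ with entries in $J$ satisfies $z\precsim e^{\oplus6}$. Splitting $k$ into its two columns gives $|k|\precsim(\beta^*\beta+\gamma^2)\oplus\beta^*\beta\precsim e^{\oplus12}$. The element
\[
y=(1-2\alpha)\oplus(F-2F_0)
\]
differs by $2k$ from the symmetry $1_C-2p_3$. By Lemmas~\ref{Schur} and~\ref{Split}, some projection splits $y\oplus0_{e'}$ within $\frac12$. This projection dominates $F_0$ and is orthogonal to $F-F_0$. Removing $F_0$ from it leaves a projection $p_4\le1\oplus e'$ which splits $(1-2\alpha)\oplus0_{e'}$ within $\frac12$. Now $(1-2\alpha)f(h)=-f(h)$ if $f$ vanishes on $[-2\dt,\infty)$, and $(1-2\alpha)f(h)=f(h)$ if $f$ vanishes on $(-\infty,2\dt]$. Therefore $p_4$ splits $h\oplus0_{e'}$ within $2\dt$.

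Finally we move $e'$ into the rank gap. By~(5), there is a partial isometry $w$ with $w^*w=e'$ such that $ww^*$ is in the hereditary subalgebra of $A$ generated by $g(h)$. Since $p_4g(h)=0$, we have $p_4\le(1-ww^*)\oplus e'$. The row $V=(1-ww^*,\ w)$ is a partial isometry from $(1-ww^*)\oplus e'$ to $1$. If $f$ vanishes on $[-3\dt,3\dt]$, then $ww^*f(h)=0$. It follows that $Vp_4V^*$ is a projection in $A$ which splits $h$ within $3\dt$.
\end{proof}

\section{A chain of ideals}\label{Sec:Ideals}

We return to $A=C^*(G)$. In this section we identify the kernels of the maps $\pi_n$, and show that their successive quotients have real rank zero. Similar chains occur in the group rings of diagonal limits of finite alternating groups~\cite{Zl}.

Set $J_0=A$. For $n\ge1$, let $J_n$ be the closed ideal generated by all products $I(U_1)\cdots I(U_n)$ with $U_1,\dots,U_n$ disjoint. These ideals decrease, and $A/J_1=\C$.

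Let $g_1,\dots,g_k\in G$ have disjoint supports, and set $b_i=\pi(g_i)-1$. Then $b_ib_l=0$ for $i\ne l$. Expanding $\prod_i\bigl((1+b_i)^{\otimes n}-1\bigr)$ therefore gives $0$ if $k>n$, and gives
\begin{equation}\label{Eq:Prod}
\pi_n\Bigl(\prod_{i=1}^n(g_i-1)\Bigr)=\sum_{s\in S_n}b_{s(1)}\otimes\cdots\otimes b_{s(n)}
\end{equation}
if $k=n$. In particular, $J_{n+1}\subset\ker(\pi_n)$.

\begin{lem}\label{Gen}
If $g_1,\dots,g_n\in G\setminus\{1\}$ have disjoint supports, then $\prod_i(1-g_i)$ generates $J_n$ as an ideal.
\end{lem}

\begin{proof}
Let $J$ be the ideal it generates, and let $U_i$ be the support of $g_i$. The groups $G_{U_i}$ are simple and commute with each other, so $J$ contains $I(U_1)\cdots I(U_n)$. Let $V_1,\dots,V_n$ be disjoint nonempty clopen sets. For large $j$, a tower of $\cP_j$ has levels in each $U_i$ and in each $V_i$. So there are nonempty clopen sets $V_i'\subset V_i$ and $g\in Q_j$ with $gV_i'\subset U_i$. Hence $J$ contains $I(V_1')\cdots I(V_n')$, and simplicity of the groups $G_{V_i}$ shows that it contains $I(V_1)\cdots I(V_n)$.
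\end{proof}

\begin{prp}\label{Faith}
For every $n\ge0$, we have $\ker(\pi_n)=J_{n+1}$.
\end{prp}

\begin{proof}
We may assume $n\ge1$. Let $\rho$ be a representation of $A$ with kernel $J_{n+1}$, let $\xi$ be a unit vector, and let $x=\sum_g\alpha_gg\in\C[G]$. It is enough to show that $\|\rho(x)\xi\|\le\|\pi_n(x)\|$. Choose $R\ge1$ with $|n_g|\le R$ whenever $\alpha_g\ne0$, and let $M\ge R+6(n+1)$.

Choose nonempty clopen sets $Y^1,\dots,Y^M$ such that the sets $T^lY^k$, for $1\le k\le M$ and $-M\le l<M$, are disjoint. Set $U_k=\bigcup_lT^lY^k$, and let $p_k$ be the projection onto the $G_{U_k}$-invariant vectors. These projections commute. Since $1-p_k$ is the support projection of $\rho(I(U_k))$, the product of any $n+1$ of the projections $1-p_k$ is zero. So $\sum_k(1-p_k)\le n$, and we can fix $k$ with $\|(1-p_k)\xi\|^2\le n/M$.

Choose a Kakutani--Rokhlin partition $\cP$ with base $Y^k$ such that the functions $n_g$, for $\alpha_g\ne0$, are constant on levels. Its heights are at least $2M$. Write $g=g_0g_1$ as in Lemma~\ref{Factor}, and set $x_0=\sum_g\alpha_gg_0$. Let $\Ld$ be the block group with one block in each tower, consisting of the $2M$ levels in $U_k$. Let $p\in\C[\Ld]$ be the average of its elements. Since $\Ld$ and the elements $g_1$ lie in $G_{U_k}$, we have
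\[
\rho(x)p_k=\rho(x_0p)p_k.
\]
By Lemma~\ref{Cycles}, an irreducible representation of $Q(\cP)$ of depth greater than $n$ does not vanish on $J_{n+1}\cap\C[Q(\cP)]$. So every constituent of $\rho|_{Q(\cP)}$ occurs in $\pi_n$, and $\|\rho(x_0p)\|\le\|\pi_n(x_0p)\|$.

Let $f\in C(X^n)$ count the coordinates which lie in $\partial$. Then $\pi_n(1-g_1)^*\pi_n(1-g_1)\le4f$. The average of $f$ over $\Ld$ is at most $nR/M$. Hence $\|\pi_n((1-g_1)p)\|\le2(nR/M)^{1/2}$. Altogether,
\[
\|\rho(x)\xi\|\le\|\pi_n(x)\|+2(nR/M)^{1/2}\sum_g|\alpha_g|+(n/M)^{1/2}\|x\|.
\]
Let $M\to\infty$.
\end{proof}

\begin{lem}\label{Sym}
Let $W\subset X$ be nonempty and clopen, and let $n\ge1$. Then $D=B_W^{\otimes n}\rtimes S_n$ is simple and has real rank zero.
\end{lem}

\begin{proof}
We have $D=C(W^n)\rtimes(\Z^n\rtimes S_n)$, and the action is minimal. The fixed point set of a nontrivial element is empty or is contained in a set $\{x\colon x_i=T_W^kx_l\}$ with $i\ne l$. Such a set has infinitely many disjoint translates, so is null for every invariant probability measure. Hence the action is topologically free, $D$ is simple~\cite{AS}, and each tracial state on $D$ is determined by its restriction to $C(W^n)$.

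By Theorem~\ref{Known}(3), $D$ is a direct limit of algebras $C^{\otimes n}\rtimes S_n$, with $C$ a finite direct sum of matrix algebras over $C(S^1)$. Such an algebra is separable, unital, and subhomogeneous. For each $m$, its space of $m$-dimensional irreducible representations is $\sigma$-compact and metrizable, and has a continuous finite-to-one map to the quotient by $S_n$ of a finite union of $n$-tori. So this space has dimension at most $n$. By Theorem~2.16 of~\cite{Ph0}, $D$ is thus a direct limit of recursive subhomogeneous algebras with no dimension growth.

Theorem~4.2 of~\cite{Ph} states that an infinite dimensional simple unital direct limit of this kind has real rank zero if the image of $K_0$ is dense in the continuous affine functions on the tracial states. By the first paragraph, it suffices to approximate $\nu\mapsto\lambda\nu(V\times V')$, uniformly over invariant probability measures $\nu$ on $W^n$, for $\lambda\in[0,1]$ and clopen sets $V\subset W$ and $V'\subset W^{n-1}$. Take a Kakutani--Rokhlin partition for $T_W$, with heights at least $L$, in which $V$ is a union of levels. From each tower having $m$ levels in $V$, select $\lfloor\lambda m\rfloor$ of them, and let $V_0$ be the union of the selected levels. Then $|\nu(V_0\times V')-\lambda\nu(V\times V')|\le1/L$ for all $\nu$.
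\end{proof}

\begin{ntn}\label{Sites}
Let $n\ge1$. Choose a nonempty clopen set $W'$ such that $W',TW',\dots,T^{2n-1}W'$ are disjoint and do not contain $y_0$. Set $W=W'\cup T^nW'$, and $W_i=T^{i-1}W$ for $1\le i\le n$. A permutation of the sets $W_i$ by powers of $T$ is an even permutation of the $2n$ translates of $W'$, so lies in $G$. We thus have $G_W^n\rtimes S_n\subset G$, and $I(W)^{\otimes n}\rtimes S_n\subset J_n$.
\end{ntn}

\begin{prp}\label{Subq}
The image of $I(W)^{\otimes n}\rtimes S_n$ in $J_n/J_{n+1}$ is a full hereditary subalgebra. It is isomorphic, via $\pi^{\otimes n}\rtimes S_n$, to the full hereditary subalgebra $\pi(I(W))^{\otimes n}\rtimes S_n$ of $B_W^{\otimes n}\rtimes S_n$. In particular, $J_n/J_{n+1}$ has real rank zero.
\end{prp}

\begin{proof}
By Proposition~\ref{Faith}, we may identify $A/J_{n+1}$ with $\pi_n(A)$. This lies in the algebra $\mathcal{S}$ of symmetric tensors in $B^{\otimes n}$. Set $\chi=1_{W_1}\otimes\cdots\otimes1_{W_n}$, and identify $B_W^{\otimes n}$ with $\chi B^{\otimes n}\chi$ using powers of $u$. For $b$ in this corner, let $\Theta(b)$ be the sum of its $n!$ images under permutations of the tensor factors. These images lie in orthogonal corners, so $\Theta$ is a homomorphism. Set $\widehat\chi=\Theta(\chi)$ and $\Theta(s)=\widehat\chi\pi_n(s)$ for $s\in S_n\subset G$. We get a homomorphism
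\[
\Theta\colon B_W^{\otimes n}\rtimes S_n\to\widehat\chi\mathcal{S}\widehat\chi,
\]
which is injective by Lemma~\ref{Sym}. It is also surjective. Indeed, $\widehat\chi=\sum_s\pi_n(s)^*\chi\pi_n(s)$, so each $y\in\widehat\chi\mathcal{S}\widehat\chi$ satisfies $\chi y=\sum_s(\chi y\pi_n(s)^*\chi)\pi_n(s)$, and symmetrizing gives $y=\sum_s\Theta(\chi y\pi_n(s)^*\chi)\Theta(s)$.

By~(\ref{Eq:Prod}), the restriction of $\pi_n$ to $I(W)^{\otimes n}\rtimes S_n$ is $\Theta\circ(\pi^{\otimes n}\rtimes S_n)$. By Theorem~\ref{Known}(4), its image is hereditary in $\mathcal{S}$, and hence in $\pi_n(J_n)$. Fullness follows from Lemmas~\ref{Gen} and~\ref{Sym}. Real rank zero is preserved by stable isomorphism and passes to hereditary subalgebras~\cite{BP}.
\end{proof}

\section{Thin projections}\label{Sec:Thin}

Here we establish the first three hypotheses of Proposition~\ref{Interp} for the ideals $J_N$. We begin with a numerical measure of size.

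\begin{dfn}
For a projection $x\in M_\infty(A)$, let $t_N(x)$ be the infimum of $\sup_{\tau\in\cT_N}\tau(y)$ over all projections $y\in M_\infty(\C[Q])$ with $x\precsim y$.
\end{dfn}

Clearly $t_N$ is subadditive on direct sums, and $t_{N+1}\le t_N$.

\begin{lem}\label{Vanish}
Let $\Ld$ be a block group. Suppose that every block has at least $L$ levels, and that the levels outside the blocks have total measure at most $1/L$ for every invariant probability measure. Then $\tau(P^\Ld_N)\le4N^2/L$ for all $\tau\in\cT_N$.
\end{lem}

\begin{proof}
We may assume $L>4N^2$. Let $\tau$ come from $\mu_1,\dots,\mu_n$, with $n\ge N$. Let $o=(o_1,\dots,o_n)$ be a random tuple of independent levels, with $o_i$ chosen according to $\mu_i$. In the permutation representation of $\Ld$ on $n$-tuples of levels, $\tau(a)$ is the expected value of $\langle a\dt_o,\dt_o\rangle$ for $a\in\C[\Ld]$.

A level in a block has measure at most $1/L$. So, with probability at least $1-N^2/L$, the levels $o_1,\dots,o_N$ are distinct and lie in blocks. For such $o$, choose disjoint sets $\Sigma_1,\dots,\Sigma_N$ of $\lfloor L/N\rfloor$ levels each, with $\Sigma_i$ containing $o_i$ and contained in its block. Let $p_i$ be the average of $\Alt(\Sigma_i)$. Then $\prod_i(1-p_i)\in J_N$, so by~(\ref{Eq:Ker}) it is orthogonal to $P_N^\Ld$. Hence $P_N^\Ld\le\sum_ip_i$. Since $\langle p_i\dt_o,\dt_o\rangle\le1/|\Sigma_i|\le2N/L$, the result follows.
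\end{proof}

\begin{prp}\label{Compare}
Let $x\in M_k(A)$ and $e\in\C[Q]$ be projections such that $t_N(x)<\inf_{\tau\in\cT_N}\tau(e)$. Then $z\precsim e$ for every positive $z\in xM_k(J_N)x$.
\end{prp}

\begin{proof}
We may assume that $x\in M_k(\C[Q])$, and that there is $\eta>0$ with $\tau(x)+2\eta<\tau(e)$ for all $\tau\in\cT_N$. Let $\ep>0$. By Lemma~\ref{Gen}, some $f\in\C[Q]$ generates $J_N$. Approximate $z^{1/2}$ by a matrix $b$ whose entries are finite sums of terms $afg$, with $a\in A$ and $g\in G$, so closely that $(z-\ep)_+\precsim xb^*bx$. Let $g^1,\dots,g^m$ be the group elements which occur, listed once for each term, and let $R\ge1$ bound all the functions $|n_{g^l}|$.

For $i$ large, let $\Ld\subset Q_i$ be the block group whose blocks are the towers of $\cP_i$ with their lowest $R$ and highest $R$ levels removed. By Lemma~\ref{Vanish}, we can fix $i$ with $m\tau(P_N^\Ld)<\eta$ for all $\tau\in\cT_N$. By Lemma~\ref{Char}(2), for large $j\ge i$ every irreducible representation $\sm$ of $Q_j$ of depth at least $N$ satisfies
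\begin{equation}\label{Eq:Rank}
\tr_\sm(x)+m\,\tr_\sm(P_N^\Ld)\le\tr_\sm(e).
\end{equation}
Fix such a $j$, so large that $x$, $e$, and $f$ are defined over $\C[Q_j]$ and that Lemma~\ref{Factor} applies to each $g^l$ and $\cP_j$. Set $P=P_N^{Q_j}$. It commutes with the entries of $x$, so $bx=bx(1-P)+bPx$. Therefore
\[
xb^*bx\precsim x(1-P)\oplus\bigoplus_{l=1}^m|fg^lP|.
\]
Write $g^l=g^l_0g^l_1$. The element $g_1^l$ commutes with $\Ld$, and $P\le P_N^\Ld$. So $fg^lP=fg_0^lP_N^\Ld g_1^lP$, and
\[
xb^*bx\precsim x(1-P)\oplus\bigoplus_{l=1}^m\bigl|fg_0^lP_N^\Ld\bigr|.
\]
The right hand side is a matrix over the finite dimensional algebra $\C[Q_j]$. It vanishes in irreducible representations of depth less than $N$, since $1-P$ and $f$ do. In the others, its rank is at most that of $e$, by~(\ref{Eq:Rank}). So it is Cuntz subequivalent to $e$. Thus $(z-\ep)_+\precsim e$ for all $\ep>0$.
\end{proof}

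We now lift $K_0$-classes. The main point is that the size $r$ in the next lemma does not depend on $j$. We use Notation~\ref{Sites}. For large $j$, the set $W$ is a union of levels of $\cP_j$. Let $\Ld_j$ be the block group with one block in each tower of $\cP_j$, consisting of all but one of the levels in $W$. Let $q_j\in\C[\Ld_j]$ be the central projection corresponding to the representations of depth exactly one. Note that $q_j\in I(W)$.

\begin{lem}\label{Circle}
Let $C$ be a finite direct sum of matrix algebras over $C(S^1)$, and let $\iota\colon C\to B_W$ be a homomorphism. There is $r$ such that, for all large $j$, there is a homomorphism $\kappa\colon C\to M_r(q_jI(W)q_j)$ for which $\pi\circ\kappa$ is homotopic to $\iota$ in some matrix algebra over $B_W$.
\end{lem}

\begin{proof}
Homomorphisms which are conjugate by a partial isometry are homotopic in a larger matrix algebra. So, by taking direct sums and matrix amplifications, it suffices to treat $C=C(S^1)$. Set $p=\iota(1)$, which we may assume is nonzero, and let $v\in pB_Wp$ be the image of the standard generator. Since $B_W$ is simple with stable rank one, it has cancellation, and $K_1$ classifies the unitaries of each nonzero corner up to homotopy. It therefore suffices to find a projection $q\in M_r(q_jI(W)q_j)$ and a unitary $v'$ in its corner with $[\pi(q)]=[p]$ and $[\pi(v')]=[v]$.

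Write $[p]=\sum_{s=1}^r[1_{V_s}]$, with each $V_s$ a nonempty proper clopen subset of $W$. This fixes $r$. Let $\ell_t$ be the size of the block in the tower $t$. The algebra $q_j\C[\Ld_j]$ is the direct sum of the algebras $M_{\ell_t-1}$ corresponding to the standard representations of the blocks. The map $\pi$ sends a minimal projection of the $t$-th summand to a projection equivalent to the characteristic function of a level of the tower $t$. For large $j$, each $V_s$ is a union of levels, at most $\ell_t-1$ of which lie in the tower $t$. So there are projections $q^s\in q_j\C[\Ld_j]$ with $[\pi(q^s)]=[1_{V_s}]$. Set $q=\bigoplus_sq^s$.

Choose a minimal projection $q'\le q^1$ in $\C[\Ld_j]$, say in the $t$-th summand. Let $\Delta\in[[T]]$ act on each level of the $t$-th block as the first return map to that level, on the omitted level as the $(-\ell_t)$-th power of the first return map, and trivially elsewhere. These first return maps are conjugate by permutations of the levels. So $\Delta$ is a product of commutators, whence $\Delta\in G_W$, and $\Delta$ commutes with $\Ld_j$. The corner of $B$ given by the block is $M_{\ell_t}\otimes B_{Y_t}$. In it, $\pi(\Delta q')$ is the tensor product of a rank one projection with the canonical unitary. So its class generates $K_1(B_W)$, and we can take $v'=\Delta^mq'+(q-q')$ for a suitable $m\in\Z$.
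\end{proof}

The use of equivariant homotopies of tensor powers in the next proof is related to~\cite{Iz}.

\begin{prp}\label{Lift}
Let $N\ge1$, let $\xi\in K_0(A/J_N)$, and let $\gamma>0$. Then $\xi$ is the image of $[x]-[x']$ for projections $x,x'\in M_\infty(A)$ with $t_N(x),t_N(x')<\gamma$.
\end{prp}

\begin{proof}
We claim that, for every $n\ge0$, each class $\zeta\in K_0(J_n/J_{n+1})$ is the image of $[x]-[x']$ for projections $x,x'\in M_\infty(J_n)$ with $t_{n+1}(x)$ and $t_{n+1}(x')$ as small as we wish.

This implies the proposition. Indeed, a class in $K_0(J_n/J_N)$, with $n<N$, differs from the image of such a difference by a class coming from $K_0(J_{n+1}/J_N)$, by exactness. Start with $\xi$ and $n=0$, repeat $N$ times, and use subadditivity of $t_N$.

For $n=0$ the claim follows from Lemma~\ref{Vanish}, using direct sums of copies of $P_1^{Q_j}$. So let $n\ge1$. Proposition~\ref{Subq} identifies $\zeta$ with a class in $K_0(B_W^{\otimes n}\rtimes S_n)$. By Theorem~\ref{Known}(3), there are $\iota\colon C\to B_W$ as in Lemma~\ref{Circle}, and projections $p,p'\in M_k(C^{\otimes n}\rtimes S_n)$, such that this class is the image of $[p]-[p']$. Let $r$ and, for large $j$, let $\kappa$ be as in that lemma.

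The permutation action on $M_r^{\otimes n}$ is implemented by a unitary representation which fixes the $n$-th tensor power of the first basis vector. Using it to untwist the crossed product, we obtain
\[
\kappa^{\otimes n}\rtimes S_n\colon C^{\otimes n}\rtimes S_n\to M_{r^n}\bigl((q_jI(W)q_j)^{\otimes n}\rtimes S_n\bigr)\subset M_{r^n}(J_n).
\]
The $n$-th tensor power of a homotopy from $\pi\circ\kappa$ to $\iota$ is equivariant. So the images $y$ and $y'$ of $p$ and $p'$ under this map are projections such that $[y]-[y']$ maps to $\zeta$.

Let $\Ld^0$ be the block group with one block in each tower of $\cP_j$, consisting of the levels outside $\bigcup_iW_i$, and let $p^0$ be its average. This projection commutes with $G_W^n\rtimes S_n$. Set $x=yp^0$ and $x'=y'p^0$. Since $y(1-p^0)$ and $y'(1-p^0)$ have entries in $J_{n+1}$, the class $[x]-[x']$ still maps to $\zeta$.

For large $j$, the base of $\cP_j$ misses $\bigcup_iW_i$. So the copies of $\Ld_j$ in the sets $W_i$, together with $\Ld^0$, form a block group $\Ld\subset Q_j$. We have $q_j^{\otimes n}p^0\le P_{n+1}^\Ld$. Hence $x$ and $x'$ are dominated by the direct sum of $kr^n$ copies of $P^\Ld_{n+1}$. As $j\to\infty$, the sizes of the blocks tend to infinity, and only $n$ levels of each tower are omitted. Since $k$ and $r$ are fixed, Lemma~\ref{Vanish} proves the claim.
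\end{proof}

\begin{cor}\label{Quot}
For every $N\ge1$, the algebra $A/J_N$ has real rank zero.
\end{cor}

\begin{proof}
An extension of algebras of real rank zero has real rank zero if the quotient map is surjective on $K_0$ (Theorem~3.14 and Proposition~3.15 of~\cite{BP}). Now use induction on $N$, with Propositions~\ref{Subq} and~\ref{Lift}.
\end{proof}

\section{Real rank zero}\label{Sec:Main}

It remains to verify the last two hypotheses of Proposition~\ref{Interp}. For this we find finite pieces of a Bernoulli shift inside $A$. The action on configurations along an orbit is central to~\cite{JM}, and commuting finite subgroups placed along towers are used in~\cite{KT,KP}.

Fix $y_1\in X$ outside the orbit of $y_0$. Let $G$ act on $\Z$ by $g(T^ny_1)=T^{g\cdot n}y_1$, and hence on $\Omega=\{\pm1\}^\Z$. This action preserves the uniform product measure $\nu$. It is essentially free, because each $g\ne1$ moves infinitely many integers. For a finite set $I\subset\Z$, let $C_I\subset C(\Omega)$ be the algebra of functions depending only on the coordinates in $I$.

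\begin{lem}\label{Lamp}
Let $I\subset\Z$ and $F\subset G$ be finite, with $1\in F$. There is a unital homomorphism $\lambda\colon C_{F\cdot I}\to\C[Q]$ such that $\tau_\infty\circ\lambda$ is integration against $\nu$, and such that $g\lambda(f)g^{-1}=\lambda(f\circ g^{-1})$ for $g\in F$ and $f\in C_I$.
\end{lem}

\begin{proof}
Choose $R$ with $F\cdot I\subset[-R,R]$. Choose a clopen neighborhood $V$ of $y_1$ such that the sets $T^nV$, for $|n|\le R$, are disjoint and do not contain $y_0$, and such that $n_g$ is constant on each of them for $g\in F$. For large $j$, these sets miss the base of $\cP_j$, and there is an involution $c\in Q_j$ supported in $V$. Then $c_n=T^ncT^{-n}$ is in $Q_j$ for $|n|\le R$. These involutions have disjoint supports, and $gc_ng^{-1}=c_{g\cdot n}$ for $g\in F$ and $n\in I$. Let $\lambda$ send the $n$-th coordinate function to $c_n$.
\end{proof}

In each of the next two proofs, we apply this lemma with $I$ and $F$ large enough to accommodate the finitely many clopen sets and group elements which appear.

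\begin{lem}\label{Gap}
Let $w\in A$ be positive and nonzero, and let $k\ge1$. There is a nonzero projection $e\in\C[Q]$ with $e^{\oplus k}\precsim w$.
\end{lem}

\begin{proof}
We have $\alpha=\tau_\infty(w)>0$. Choose $w'\in\C[G]$ with $\tau_\infty(w')=\alpha$ and $\|w-w'\|<\alpha/2$. By essential freeness, there is a nonempty clopen set $Z\subset\Omega$ such that $gZ\cap Z=\varnothing$ for all $g\ne1$ in the support of $w'$. By Poincar\'e recurrence, some point of $Z$ with trivial stabilizer has $k$ distinct translates in $Z$. So some clopen neighborhood $Z'$ of this point has $k$ disjoint translates contained in $Z$.

Set $p=\lambda(1_Z)$ and $e=\lambda(1_{Z'})$. Then $e\ne0$ and $e^{\oplus k}\precsim p$. Also $pw'p=\alpha p$, so $pwp\ge\frac12\alpha p$ and $p\precsim w$.
\end{proof}

\begin{lem}\label{Tile}
Let $h\in\C[G]$ be selfadjoint and let $\gamma>0$. There is a projection $E\in\C[Q]$ such that $\tau_\infty(E)<\gamma$ and $h-EhE$ has finite spectrum.
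\end{lem}

\begin{proof}
Let $S$ be the support of $h$. Since $G$ is amenable and acts essentially freely, the Rokhlin lemma of Ornstein and Weiss~\cite{OW} provides finite sets $K_1,\dots,K_m\subset G$ and measurable sets $Z_1,\dots,Z_m\subset\Omega$ with the following properties. The sets $gZ_i$, for $1\le i\le m$ and $g\in K_i$, are disjoint, and the union $Z$ of those with $Sg\subset K_i$ has measure greater than $1-\gamma$. We may take the sets $Z_i$ to be clopen: approximate them in measure by clopen sets, and remove the small clopen subsets responsible for overlaps.

The elements $g\lambda(1_{Z_i})g'^{-1}$, for $g,g'\in K_i$, are systems of matrix units. Together with $1$, they span a finite dimensional C*-algebra $D$. Set $E=1-\lambda(1_Z)$. Then $\tau_\infty(E)<\gamma$, and $E$ and $h(1-E)$ are in $D$. So $h-EhE=h(1-E)+(1-E)hE$ is in $D$.
\end{proof}

\begin{thm}\label{Main}
Let $T$ be a minimal homeomorphism of the Cantor set. Then $C^*([[T]]')$ has real rank zero.
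\end{thm}

\begin{proof}
Let $h\in\C[G]$ be selfadjoint and let $\dt>0$. It suffices to show that $h$ is within $6\dt$ of an invertible selfadjoint element. Let $g\ge0$ be a continuous function which is nonzero exactly on $(2\dt,3\dt)$. If $g(h)=0$, then $h-\frac52\dt$ is invertible, and we are done.

Otherwise, Lemma~\ref{Gap} gives a nonzero projection $e\in\C[Q]$ with $e^{\oplus24}\precsim g(h)$. Set $\gamma=\frac12\tau_\infty(e)$, and choose $E$ as in Lemma~\ref{Tile}. By Lemma~\ref{Char}(1), there is $N$ such that
\[
t_N(E)<\gamma<\inf_{\tau\in\cT_N}\tau(e).
\]
We apply Proposition~\ref{Interp} with $J=J_N$. By Proposition~\ref{Compare}, every projection $x$ with $t_N(x)<\gamma$ is small.

Hypothesis~(1) is Corollary~\ref{Quot}, and~(2) follows from Proposition~\ref{Lift}. For~(3), the projection $P_N^{Q_j}$ is a lift of the identity of $A/J_N$, by~(\ref{Eq:Ker}) and Proposition~\ref{Faith}. By Lemma~\ref{Vanish}, $t_N(1_s\otimes P_N^{Q_j})<\gamma$ for large $j$. Hypotheses~(4) and~(5) hold by the choices of $E$ and $e$.

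So some projection splits $h$ within $3\dt$, and Lemma~\ref{Split} completes the proof.
\end{proof}

The commutator subgroup can't be replaced by $[[T]]$, since the index map makes $C(S^1)$ a quotient of $C^*([[T]])$. Nor can the conclusion be improved to AF, by Section~3 of~\cite{Sc}. The two most familiar classes of systems give the following.

\begin{cor}
Let $G=[[T]]'$.
\begin{itemize}
\item[(1)] If $T$ is a minimal subshift, then $G$ is an infinite finitely generated simple amenable group whose C*-algebra has real rank zero and is not AF.
\item[(2)] If $T$ is an odometer, then $G$ is a simple, locally virtually abelian group whose C*-algebra has real rank zero and is not AF.
\end{itemize}
In particular, Scarparo's question on odometers, in Section~4 of~\cite{Sc}, has a positive answer.
\end{cor}

\begin{proof}
Finite generation in~(1) is proved in~\cite{Mt}. In~(2), the group $[[T]]$ is an increasing union of groups $\Z^n\rtimes S_n$; see Section~4 of~\cite{Sc}. The rest follows from Theorems~\ref{Known} and~\ref{Main} and the preceding remark.
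\end{proof}

\end{document}
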